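\documentclass[11pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newcommand{\HH}{\mathbb H}
\newcommand{\CC}{\mathbb C}

\title{Lyapunov Exponents of Large Complex Projective Structures:
All-Order Asymptotics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Deroin and Dujardin attached a Lyapunov exponent \(\chi\) and a degree
to each complex projective structure on a compact Riemann surface \(X\)
of genus \(g\geq2\). We determine the behavior of both at infinity, to
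all orders, along almost every ray of quadratic differentials. The
expansion begins with
\[
\chi(t^2q)=\frac{\ell_X(\lambda_q)}{2\pi^2(g-1)}\,t+O(t^{-1}),
\]
where \(\ell_X(\lambda_q)\) is the hyperbolic length of the vertical
lamination of \(q\). Every coefficient is a convergent sum of WKB
periods over the saddle connections of \(q\). We also compute the
scaling limit of the bifurcation current. On a generic complex line it
is carried by the countably many rays with a vertical saddle connection,
and it charges each of them. The principal difficulty is that \(\chi\)
involves arbitrarily long paths at a fixed value of \(t\), and such
paths are beyond the reach of the WKB method.
\end{abstract}

\section{Introduction}

Complex projective structures are the geometric form of second-order
linear differential equations on Riemann surfaces. Gallo, Kapovich and
Marden \cite{GKM} characterized their holonomy representations and
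proposed to study how the holonomy degenerates when the Riemann surface
is fixed. Dumas \cite{Dumas} showed that the logarithmic size of the
holonomy is comparable to the square root of the norm of the Schwarzian
derivative, and he identified the limiting action on a tree in generic
directions.

These results concern one loop at a time. Deroin and Dujardin
\cite{DD1,DD2} studied invariants that involve all loops at once: the
Lyapunov exponent, the degree and the bifurcation current. Their
behavior for large projective structures has remained undetermined. An
upper bound for the exponent follows from \cite{Dumas}, and Costantini
\cite{Cos} proved, for opers of any rank, that the top exponent is
unbounded. To our knowledge, no asymptotic formula has been available,
even at leading order.

More precisely, let \(X=\Gamma\backslash\HH\) be a compact hyperbolic
surface of genus \(g\), and let \(Q(X)\) be its space of holomorphic
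quadratic differentials. For \(\phi\in Q(X)\), the ratio of two
independent solutions of
\begin{equation}
y''=\phi(z)\,y,\qquad z\in\HH,
\label{eq:ode}
\end{equation}
is the developing map of a projective structure with Schwarzian
\(-2\phi\), and all projective structures on \(X\) arise in this way.
Denote the holonomy by \(\rho_\phi:\Gamma\to\mathrm{PSL}(2,\CC)\). The
Lyapunov exponent \(\chi(\phi)\) is the exponential growth rate of
\(\|\rho_\phi\|\) along a typical hyperbolic geodesic. The normalized
degree \(\delta(\phi)\) is the number of preimages of a point under the
developing map per unit area of a large hyperbolic disk. By \cite{DD2},
\begin{equation}
\chi(\phi)=\frac12+2\pi\delta(\phi).
\label{eq:DD}
\end{equation}

Our formula uses the flat geometry of a differential \(q\in Q(X)\) with
simple zeros. Let \(\lambda_q\) be the measured geodesic lamination
corresponding to the vertical foliation \(|\re\sqrt q|\). A saddle
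connection \(\sigma\) is a flat geodesic segment that joins two zeros
and has none in its interior. Its length is denoted by \(|\sigma|\). We
call \(q\) \emph{Diophantine} if there are \(c,\kappa>0\) with
\begin{equation}
\Bigl|\re\int_\sigma\sqrt q\,\Bigr|\geq c\,|\sigma|^{-\kappa}
\label{eq:dioph}
\end{equation}
for all saddle connections. For every \(q\) with simple zeros,
\(e^{i\theta}q\) is Diophantine for almost every \(\theta\).

Two kinds of data are attached to \(\sigma\). The first is the sequence
of WKB periods \(Z_0(\sigma)=\int_\sigma\sqrt q\), \(Z_1(\sigma)\),
\(Z_2(\sigma),\ldots\), which we recall in Section~2. Their common sign
is fixed by \(\re Z_0(\sigma)>0\). The second is a frequency. For a unit
tangent vector \(v\), take the hyperbolic geodesic segment of length
\(T\) starting at \(v\), and pull it tight in the flat metric with its
endpoints fixed. Let \(n_\sigma(v,T)\) be the number of times the
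resulting path runs over \(\sigma\), and put
\begin{equation}
\nu_q(\sigma)=\lim_{T\to\infty}\frac1T\int_{T^1X}n_\sigma(v,T)\,dm(v),
\label{eq:freq}
\end{equation}
where \(m\) is the Liouville probability measure. We shall see that
these limits exist, are positive, and satisfy
\(\sum_\sigma\nu_q(\sigma)e^{c|\sigma|}<\infty\) for some \(c>0\).

\begin{theorem}\label{thm:main}
Let \(q\) be Diophantine. For every integer \(N\geq0\), as
\(t\to+\infty\),
\[
\chi(t^2q)=\sum_{k=0}^N\Lambda_k(q)\,t^{1-2k}+O(t^{-2N-1}),
\qquad
\Lambda_k(q)=\sum_\sigma\nu_q(\sigma)\re Z_k(\sigma).
\]
Each of the sums over \(\sigma\) converges absolutely, and
\[
\Lambda_0(q)=\frac{\ell_X(\lambda_q)}{2\pi^2(g-1)}.
\]
\end{theorem}

By \eqref{eq:DD}, the degree also has a complete expansion, beginning
with
\[
\delta(t^2q)=\frac{\ell_X(\lambda_q)}{4\pi^3(g-1)}\,t-\frac1{4\pi}
+O(t^{-1}).
\]

The difficulty lies in the order of two limits. The WKB method describes
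a fixed path as \(t\to\infty\), whereas \(\chi\) is defined by fixing
\(t\) and letting the path grow. A typical geodesic eventually follows
every saddle connection, including those with
\(|\re Z_0(\sigma)|<1/t\). Along these, neither WKB solution dominates
the other. A single such passage could, in principle, cancel all the
growth accumulated before it.

We proceed in two steps. First we treat loops of length
\(O((\log t)^2)\). The vertical leaves that cross such a loop develop
onto a slit rectangle. Inside it we find a path on which
\(\re\int\sqrt q\) is nondecreasing and which stays away from the zeros.
This gives WKB estimates of every order, with losses that are polynomial
in the length of the loop. Then we show that these loops already
determine \(\chi\) up to an error smaller than any power of \(t^{-1}\).
The reason is that two different pasts which are both cancelled by the
same future must cancel each other. This last event involves only short
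loops, and its probability is exponentially small in their length.

The function \(\chi\) is plurisubharmonic, and the support of
\(T_{\mathrm{bif}}=dd^c\chi\) is the bifurcation locus of the family
\((\rho_\phi)\) \cite{DD1}. Our second result describes this current at
infinity. Let \(\mu_q=\frac1{2\pi}\Delta_\zeta\,\chi(\zeta q)\) be its
slice on the line \(\CC q\). Let
\(\theta_\sigma\in\mathbb R/2\pi\mathbb Z\) be the angle for which
\(\sigma\) is vertical for \(e^{i\theta_\sigma}q\).

\begin{theorem}\label{thm:current}
As \(t\to+\infty\), the functions \(t^{-1}\chi(t^2\phi)\) converge in
\(L^1_{\mathrm{loc}}(Q(X))\) to \(\ell_X(\lambda_\phi)/(2\pi^2(g-1))\),
and hence their currents \(dd^c\) converge as well. If \(q\) has simple
zeros and \(I\) is an arc of angles whose endpoints are not among the
\(\theta_\sigma\), then
\[
\lim_{R\to\infty}\frac{\mu_q\{|\zeta|<R,\ \arg\zeta\in I\}}{\sqrt R}
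=\frac1\pi\sum_{\theta_\sigma\in I}\nu_q(\sigma)\,|\sigma|.
\]
\end{theorem}

A related leading-order theorem was proved by Dujardin and Favre
\cite{DF} for families of representations that are meromorphic at the
degenerate parameter. It does not apply here, since \(\rho_{t^2q}\) has
an essential singularity at \(t=\infty\). Error bounds for WKB solutions
on monotone paths are classical \cite[Chapter~6]{Olver}. The higher
periods are those of Voros \cite{Voros}, and their role in the
asymptotics of holonomy is developed in \cite{GMN}. The approximation of
a Lyapunov exponent by a difference of two finite-scale averages is
familiar from the work of Goldstein and Schlag \cite{GS}.

Section~2 collects the facts we need about the geodesic flow, the flat
metric and the WKB series. Section~3 contains the estimate for short
loops. In Section~4 we construct the frequencies, pass from short loops
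to the Lyapunov exponent, and prove both theorems.

\section{Preliminaries}

Throughout, \(q\) has simple zeros. The letters \(C\) and \(c\) denote
positive constants that may depend on \(X\), \(q\), a base point and the
order \(N\), but not on \(t\).

Choose a base point \(o\in\HH\) with \(q(o)\neq0\), and a bounded Borel
fundamental domain \(\mathcal D\) containing it. Write \(G_s\) for the
geodesic flow. For \(v\in T^1X\), let \(s\mapsto v(s)\) be the lift of
its geodesic with \(v(0)\in\mathcal D\), and define
\(\gamma_n=\gamma_n(v)\in\Gamma\) by \(v(n)\in\gamma_n\mathcal D\). Then
\(\gamma_j(v)^{-1}\gamma_k(v)=\gamma_{k-j}(G_jv)\), and
\begin{equation}
\chi(\phi)=\lim_{n\to\infty}\frac1n\int\log\|\rho_\phi(\gamma_n)\|\,dm
\label{eq:chi}
\end{equation}
for any matrix norm. This geodesic exponent equals the Brownian exponent
used in \cite{DD2}; see \cite{DD1}. Gronwall's inequality for
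\((\tau y,y')\), with \(\tau=1+\|\phi\|^{1/2}\), applied along paths
representing a finite set of generators of \(\Gamma\), gives
\begin{equation}
0\leq\chi(\phi)\leq C\bigl(1+\|\phi\|^{1/2}\bigr).
\label{eq:upper}
\end{equation}
We use the large deviation theorem for Anosov flows \cite{Kifer} in the
following form. For each continuous function \(f\) on \(T^1X\) and each
\(\varepsilon>0\), there are \(C,c>0\) such that
\begin{equation}
m\Bigl\{v:\Bigl|\frac1T\int_0^Tf(G_sv)\,ds-\int f\,dm\Bigr|
\geq\varepsilon\Bigr\}\leq Ce^{-cT},\qquad T>0.
\label{eq:LD}
\end{equation}

We turn to the flat metric \(|q|\) on \(\HH\); see \cite{Strebel,BH}. It
is a proper \(\mathrm{CAT}(0)\) metric with cone angle \(3\pi\) at each
zero, and it is quasi-isometric to the hyperbolic metric \(d_\HH\). Any
two points are joined by a unique flat geodesic \([x,y]_q\). It lies
within bounded Hausdorff distance of the hyperbolic segment from \(x\)
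to \(y\). A chain of straight segments meeting at zeros is a geodesic
exactly when both angles at each vertex are at least \(\pi\). We denote
the flat distance to the set of zeros by \(r\).

The width
\[
d_q(x,y)=\int_{[x,y]_q}|\re\sqrt q|
\]
is the measure of the set of vertical leaves that separate \(x\) from
\(y\). It is therefore a pseudometric. It is additive along flat
geodesics, and \(d_q\leq Cd_\HH\). Hence, if \(x,y,z\) lie in this order
on a hyperbolic geodesic,
\begin{equation}
d_q(x,z)\geq d_q(x,y)+d_q(y,z)-C_0.
\label{eq:additive}
\end{equation}
For a pseudometric \(d\), the Gromov product is
\((x|y)_o=\frac12(d(o,x)+d(o,y)-d(x,y))\). For \(d_q\) it is at most
\(d_q(o,z)\) for every \(z\in[x,y]_q\). Thus
\begin{equation}
(x|y)^q_o\leq C\,(x|y)^\HH_o+C.
\label{eq:gromov}
\end{equation}

The lamination \(\lambda_q\) is obtained by replacing each vertical leaf
by the hyperbolic geodesic at bounded distance from it \cite{Levitt}. It
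follows that \(d_q(x,y)\) differs by a bounded amount from the
\(\lambda_q\)-measure of the hyperbolic segment from \(x\) to \(y\). By
Crofton's formula, a geodesic crosses an arc of length \(\ell\) on
average \(2\ell/(\pi\operatorname{Area}X)\) times per unit time. Since
\(\operatorname{Area}X=4\pi(g-1)\), we obtain
\begin{equation}
\int d_q(v(0),v(T))\,dm=\frac{\ell_X(\lambda_q)}{2\pi^2(g-1)}\,T+O(1).
\label{eq:crofton}
\end{equation}

We next recall the WKB series. Let \(\widehat X\to X\) be the double
cover on which \(\omega=\sqrt q\) is single valued. In a natural
coordinate \(w=\int\omega\), the function \(\psi=(dw/dz)^{1/2}y\)
transforms \eqref{eq:ode}, with \(\phi=t^2q\), into
\begin{equation}
\psi''=(t^2+V)\psi,\qquad V=-\tfrac12\{z;w\}.
\label{eq:normal}
\end{equation}
Here \(\{z;w\}\) is the Schwarzian derivative, and from now on primes
denote derivatives in \(w\). The function \(V\) is meromorphic on \(X\).
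Near a zero one has \(z-z_0\sim\mathrm{const}\cdot w^{2/3}\). Hence
\(V=O(r^{-2})\), and Cauchy's estimates give \(V^{(j)}=O(r^{-2-j})\).

The equation
\[
S^2+S^{1/2}\bigl(S^{-1/2}\bigr)''=t^2+V
\]
has a unique formal solution \(S=\sum_{k\geq0}a_kt^{1-2k}\) with
\(a_0=1\). For example, \(a_1=V/2\). By induction, \(a_k\) is a
polynomial in the \(V^{(j)}\), homogeneous of weight \(2k\) when
\(V^{(j)}\) has weight \(j+2\). In particular it is unchanged under
\(w\mapsto-w\), so it is a meromorphic function on \(X\), and
\(a_k^{(j)}=O(r^{-2k-j})\). Put
\[
S_N=\sum_{k=0}^Na_kt^{1-2k},\qquad
R_N=t^2+V-S_N^2-S_N^{1/2}\bigl(S_N^{-1/2}\bigr)''.
\]
For \(|t|r\geq C\), the expression \(t^{-2}R_N\) is a uniformly bounded
holomorphic function of \(t^{-2}\) that vanishes to order \(N+1\) at the
origin. By the Schwarz lemma,
\begin{equation}
|S_N-t|\leq\frac{C}{tr^2},\qquad
|R_N|\leq Ct^2(tr)^{-2N-2}\qquad\text{when }tr\geq C.
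\label{eq:remainder}
\end{equation}

The forms \(\omega_k=a_k\omega\) are odd under the involution of
\(\widehat X\), and their poles lie at its fixed points. Their residues
therefore vanish. Near a branch point, \(\omega_k\) has a unique odd
meromorphic primitive, and we use it to define integrals that start at
that point. With this convention, \(\int_\alpha\omega_k\) is defined for
every path \(\alpha\) in \(\widehat X\). It is additive, and it depends
only on the homology class of \(\alpha\) relative to its endpoints. For
a nonvertical flat segment \(\sigma\) in \(X\), choose an oriented lift
\(\widehat\sigma\) with \(\re\int_{\widehat\sigma}\omega>0\), and define
\[
Z_k(\sigma)=\int_{\widehat\sigma}\omega_k.
\]
The two possible choices give the same value.

A path of flat length at most \(L\), with endpoints in a fixed finite
subset of \(\widehat X\), has a relative homology class of norm
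\(O(1+L)\). So the integrals of \(\omega\) over such paths take at most
\(C(1+L)^D\) values, for a fixed \(D\). By the Borel--Cantelli lemma,
\(e^{i\theta}q\) is Diophantine for almost every \(\theta\), as claimed
in the introduction.

When \(q\) is Diophantine, we choose \(o\) on a horizontal ray from a
zero, at a small distance \(u\) from it, so that \(r(o)=u\). A segment
from \(o\) to a zero has period \(\pm u+P\), where \(P\) is the period
of a path between branch points. The same count shows that, for almost
every \(u\) and after changing \(c\) and \(\kappa\), inequality
\eqref{eq:dioph} also holds for all straight segments from \(o\) to a
zero. We fix such a \(u\). No vertical segment joins two points of
\(\Gamma o\), since a closed vertical leaf lies in a cylinder bounded by
vertical saddle connections.

Finally, let \(\mathcal S\) be the set of \(\Gamma\)-orbits of
unoriented straight segments whose endpoints are zeros or points of
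\(\Gamma o\), and which have no zero in their interior. Their lengths
are bounded below, and the homology bound gives
\begin{equation}
|Z_k(\sigma)|\leq C_k|\sigma|
\qquad\text{for all nonvertical }\sigma\in\mathcal S.
\label{eq:periodbound}
\end{equation}
Cut \([o,\gamma o]_q\) at the zeros, and let \(\mathbf n_\sigma(\gamma)\)
be the number of pieces in the orbit \(\sigma\). We regard
\(\mathbf n(\gamma)\) as a vector indexed by \(\mathcal S\), with the
norm \(\|\mathbf n\|=\sum_\sigma|\mathbf n_\sigma|\,|\sigma|\).

\section{All-Order Estimates for the Holonomy of Short Loops}

In this section \(q\) is Diophantine. A path that avoids the zeros is
called \emph{monotone} if \(\re w\) is nondecreasing along it, for a
continuous choice of the natural coordinate. This choice lifts the path
to \(\widehat X\). We first represent every loop by a monotone path,
with control of its length and of its distance to the zeros.

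\begin{proposition}\label{prop:path}
Let \(\gamma\in\Gamma\) be nontrivial, and suppose that
\([o,\gamma o]_q\) has length at most \(L-1\). There is a monotone path
\(\alpha\) from \(o\) to \(\gamma o\), of flat length at most
\(CL^{\kappa+2}\), on which \(r\geq cL^{-\kappa}\), and for which
\begin{equation}
\int_\alpha\omega_k=\sum_{\sigma\in\mathcal S}
\mathbf n_\sigma(\gamma)Z_k(\sigma),\qquad k\geq0.
\label{eq:pathperiod}
\end{equation}
\end{proposition}

\begin{proof}
No piece of \([o,\gamma o]_q\) is vertical. At a zero on this geodesic,
the three vertical prongs are spaced by \(\pi\), and the angle on each
side of the geodesic is at least \(\pi\). So each side contains a prong,
and one side contains exactly one. The two sectors adjacent to that
prong develop onto a disk slit along a vertical radius, with the
incoming segment in the left half and the outgoing segment in the right
half. We push the geodesic slightly so that it crosses this prong.

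Doing this at each zero gives a piecewise straight path \(\beta\) of
length at most \(L\), which avoids the zeros and along which \(\re w\)
is strictly increasing. Its lift is homotopic in \(\widehat X\) to the
concatenation of the lifts \(\widehat\sigma\). Hence \(\beta\) satisfies
\eqref{eq:pathperiod}. It remains to move \(\beta\) away from the zeros.

Normalize \(w(o)=0\) and put \(b=d_q(o,\gamma o)\leq L\). Extend
\(\beta\) horizontally by \(u/2\) at each end. The extended path
develops onto the graph of a function \(f\) on \(J=[-u/2,b+u/2]\), with
\(|f|\leq L\). Consider the rectangle \(B=J\times[-L-2,L+2]\). From the
point of \(\beta\) with abscissa \(s\), follow the vertical leaf in both
directions until it meets a zero or its developed image leaves \(B\).
Call the developed position of such a zero a \emph{tip}. Remove from
\(B\) the closed vertical slit that runs from each tip away from the
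graph, and let \(\Omega\) be what remains. Following the leaves defines
a local isometry from \(\Omega\) to the complement of the zeros in
\(\HH\). The set \(\Omega\) retracts vertically onto the graph, so it is
simply connected.

There are finitely many tips. Indeed, only finitely many zeros lie
within distance \(2L+2\) of \(\beta\), and a prong of bounded length
crosses \(\beta\) finitely often. Two tips cannot have the same
abscissa, because there is no vertical saddle connection. The open strip
between two consecutive tips contains no slit, so the straight segment
joining them is the developed image of a saddle connection of length
\(O(L)\). In the same way, each of the points \((0,0)\) and
\((b,f(b))\) is joined by a straight segment to the first tip on either
side of it, and no tip has abscissa \(0\) or \(b\). By \eqref{eq:dioph}
and the choice of \(o\), the abscissas of the tips are separated from
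each other, and from \(0\) and \(b\), by at least
\[
\eta=cL^{-\kappa}.
\]
We may assume that \(\eta\leq\min(u,1)\).

Let \(s_1<\cdots<s_p\) be the abscissas of tips in \((0,b)\), so that
\(p\leq L/\eta\). Put \(h_j=-L-1\) if the slit at \(s_j\) points upward,
and \(h_j=L+1\) if it points downward. Starting from \((0,0)\), for
\(j=1,\ldots,p\), move vertically to height \(h_j\) and then
horizontally to abscissa \(s_j+\eta/2\). Finish by moving horizontally
to abscissa \(b\) and vertically to \((b,f(b))\).

Let \(\alpha\) be the image of this staircase in \(\HH\). It is monotone
and has length at most \(CL^2/\eta\). The open disk of radius \(\eta/2\)
about any point of the staircase lies in \(\Omega\), so \(r\geq\eta/2\)
on \(\alpha\). Since \(\Omega\) is simply connected, \(\alpha\) is
homotopic to \(\beta\) in the complement of the zeros, which gives
\eqref{eq:pathperiod}.
\end{proof}

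Fix \(N\geq1\). Where \(tr\geq C\), associate with a solution \(\psi\)
of \eqref{eq:normal} the vector \(U=(U_1,U_2)\) determined by
\[
U_1+U_2=S_N^{1/2}\psi,\qquad
U_1-U_2=S_N^{-1}\bigl(S_N^{1/2}\psi\bigr)'.
\]
The Euclidean norm \(|U|\) is independent of the sign of \(w\) and of
the branches of the square roots, and the construction is
\(\Gamma\)-equivariant. For large \(t\), we give the solution space the
Hermitian norm \(|U(o)|\). Write \(\rho_t=\rho_{t^2q}\), and use the
corresponding operator norm from now on. Since \(\|A\|=\|A^{-1}\|\) in
\(\mathrm{SL}(2,\CC)\), the number \(\|\rho_t(\gamma)\|\) is the norm of
the transfer matrix \(U(o)\mapsto U(\gamma o)\).

\begin{theorem}\label{thm:short}
Fix \(K>0\). For all sufficiently large \(t\), and uniformly over all
\(\gamma\in\Gamma\) with \(d_\HH(o,\gamma o)\leq K(\log t)^2\),
\begin{equation}
\log\|\rho_t(\gamma)\|
=\sum_{k=0}^Nt^{1-2k}\sum_{\sigma\in\mathcal S}
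\mathbf n_\sigma(\gamma)\re Z_k(\sigma)+e_t(\gamma),
\label{eq:short}
\end{equation}
where \(e_t(\gamma)=O(1)\), and \(e_t(\gamma)=O(t^{-2N})\) if
\(d_q(o,\gamma o)\geq1\). Moreover,
\begin{equation}
\log\|\rho_t(\gamma)\|=t\,d_q(o,\gamma o)+O(1).
\label{eq:rough}
\end{equation}
\end{theorem}

\begin{proof}
We may assume that \(\gamma\) is nontrivial. Take the path \(\alpha\) of
Proposition~\ref{prop:path}, with \(L=O((\log t)^2)\). Differentiating
the definition of \(U\) and using \eqref{eq:normal}, we find
\[
U'=\bigl(\diag(S_N,-S_N)+E\bigr)U,\qquad
E=\frac{R_N}{2S_N}\begin{pmatrix}1&1\\-1&-1\end{pmatrix}.
\]
The length of \(\alpha\) and the maximum of \(r^{-1}\) on it are bounded
by powers of \(\log t\). For large \(t\), \eqref{eq:remainder} therefore
gives
\begin{equation}
\int_\alpha|S_N-t|\,|dw|\leq1,\qquad
\int_\alpha\|E\|\,|dw|\leq t^{-2N}.
\label{eq:integrals}
\end{equation}

Put \(\widetilde U=e^{-\int S_Ndw}U\). Then
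\(\widetilde U'=(\diag(0,-2S_N)+E)\widetilde U\). Since \(\alpha\) is
monotone, \(\re\int S_N\,dw\geq-1\) on each of its subarcs. So the
propagator of the diagonal part has norm at most \(e^2\) on each subarc.
Duhamel's formula, Gronwall's inequality and \eqref{eq:integrals} show
that the transfer matrix of \(U\) along \(\alpha\) is
\[
e^{\Pi}\bigl(\diag(1,e^{-2\Pi})+O(t^{-2N})\bigr),\qquad
\Pi=\int_\alpha S_N\,dw.
\]
By \eqref{eq:pathperiod}, \(\re\Pi\) is the double sum in
\eqref{eq:short}. By \eqref{eq:integrals}, it differs from
\(t\,d_q(o,\gamma o)\) by at most \(1\). The norm of
\(\diag(1,e^{-2\Pi})\) lies between \(1\) and \(e^2\), and it equals
\(1\) when \(d_q(o,\gamma o)\geq1\). All the assertions follow.
\end{proof}

\section{The Global Estimate and the Asymptotic Expansion}

We begin with the statistics of the flat geodesics
\([o,\gamma_no]_q\). The next three statements hold for every \(q\) with
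simple zeros. Put \(d_0=\diam\mathcal D+1\), measured in the hyperbolic
metric.

\begin{lemma}\label{lem:gate}
Let \(\widetilde\sigma\subset\HH\) be a lift of a saddle connection.
There are a nonempty bounded open set \(\mathcal O\subset T^1\HH\) and a
number \(T_0>0\) with the following property. If \(v\in\mathcal O\),
\(s_1\leq-T_0\) and \(s_2\geq T_0\), and if
\(d_\HH(x,v(s_1))\leq d_0\) and \(d_\HH(y,v(s_2))\leq d_0\), then
\([x,y]_q\) contains \(\widetilde\sigma\).
\end{lemma}

\begin{proof}
Let \(z_\pm\) be the endpoints of \(\widetilde\sigma\). From each of
them, draw a flat geodesic ray that makes the angle \(3\pi/2\) with
\(\widetilde\sigma\) on both sides. Together with \(\widetilde\sigma\),
these rays form a complete geodesic, so their endpoints
\(\xi_\pm\in\partial\HH\) are distinct.

If \(x\to\xi_\pm\) in the closed disk, then \([z_\pm,x]_q\) converges to
the corresponding ray on compact sets. Hence \(\xi_\pm\) have
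neighborhoods \(W_\pm\) such that, for \(x\in W_\pm\), the geodesic
\([z_\pm,x]_q\) makes angles greater than \(\pi\) with
\(\widetilde\sigma\) on both sides. For \(x\in W_-\) and \(y\in W_+\),
the concatenation of \([x,z_-]_q\), \(\widetilde\sigma\) and
\([z_+,y]_q\) is then a geodesic. Take for \(\mathcal O\) a small
neighborhood of a vector tangent to the hyperbolic geodesic from
\(\xi_-\) to \(\xi_+\), and take \(T_0\) large.
\end{proof}

\begin{proposition}\label{prop:freq}
The limits \eqref{eq:freq} exist and are positive, and
\(\sum_\sigma\nu_q(\sigma)e^{c|\sigma|}<\infty\) for some \(c>0\).
Extend \(\nu_q\) by zero to the elements of \(\mathcal S\) that are not
saddle connections. Then
\begin{equation}
\Bigl\|\int\bigl(\mathbf n(\gamma_{n+1})-\mathbf n(\gamma_n)\bigr)dm
-\nu_q\Bigr\|\leq Ce^{-cn}.
\label{eq:freqrate}
\end{equation}
Moreover,
\begin{equation}
\sum_\sigma\nu_q(\sigma)\Bigl|\re\int_\sigma\sqrt q\,\Bigr|
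=\frac{\ell_X(\lambda_q)}{2\pi^2(g-1)}.
\label{eq:leading}
\end{equation}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:gate} to one saddle connection, and define
\[
\tau(v)=T_0+1+\inf\{s\geq T_0:
G_sv\text{ lies in the image of }\mathcal O\}.
\]
By \eqref{eq:LD}, applied to a nonzero nonnegative function supported in
that image, \(m\{\tau>s\}\leq Ce^{-cs}\). By the lemma, there is a zero
\(z(v)\) within distance \(C\tau(v)\) of \(v(0)\) such that
\begin{equation}
z(v)\in[x,y]_q\quad\text{whenever}\quad
d_\HH(x,v(0))\leq d_0,\quad d_\HH(y,v(s))\leq d_0,\quad s\geq\tau(v).
\label{eq:cut}
\end{equation}

Since \(m\) is invariant, the integral in \eqref{eq:freqrate} equals
\(\int J_n\,dm\), where
\[
J_n=\mathbf n(\gamma_{-1}^{-1}\gamma_n)-\mathbf n(\gamma_n).
\]
For \(n\geq\tau(v)\), the geodesics \([\gamma_{-1}o,\gamma_no]_q\) and
\([o,\gamma_no]_q\) coincide beyond \(z(v)\). Thus \(J_n(v)\) is
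independent of \(n\geq\tau(v)\), and \(\|J_n(v)\|\leq C\tau(v)\) for all
\(n\geq0\). It follows that \(\int J_n\,dm\) converges exponentially
fast to a vector \(\nu\). The entries of \(J_n\) are integers, so every
segment occurring in it has length at most \(C\tau(v)\). This gives
\(\sum_\sigma|\nu(\sigma)|e^{c|\sigma|}<\infty\) for small \(c\).

Taking Ces\`aro means, we get
\begin{equation}
\nu=\lim_{n\to\infty}\frac1n\int\mathbf n(\gamma_n)\,dm.
\label{eq:cesaro}
\end{equation}
At most two pieces of \([o,\gamma_no]_q\) fail to be saddle connections,
so \(\nu\) vanishes on such segments. Now let \(n=\lfloor T\rfloor\).
Applying \eqref{eq:cut} at both ends shows that \([v(0),v(T)]_q\) and
\([o,\gamma_no]_q\) coincide outside arcs of total length at most
\(C(\tau(v)+\tau(-G_nv))\). The integral of this bound is independent of
\(n\). So the limit \eqref{eq:freq} exists and equals \(\nu(\sigma)\).

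To prove positivity, apply Lemma~\ref{lem:gate} to a lift of the given
\(\sigma\). The mean time that the orbit segment
\(\{G_sv:T_0\leq s\leq T-T_0\}\) spends in the image of \(\mathcal O\)
grows linearly in \(T\). A lifted orbit spends a bounded time in each
translate of \(\mathcal O\). Each translate that it meets forces
\([v(0),v(T)]_q\) to contain a different lift of \(\sigma\). Hence
\(\nu_q(\sigma)>0\).

Finally,
\(\sum_\sigma\mathbf n_\sigma(\gamma)|\re\int_\sigma\sqrt q|
=d_q(o,\gamma o)\), so \eqref{eq:leading} follows from
\eqref{eq:cesaro} and \eqref{eq:crofton}.
\end{proof}

The next lemma says that the width grows linearly, and that two random
pasts with the same future separate early. Let
\(\xi^\pm(v)\in\partial\HH\) be the endpoints of \(s\mapsto v(s)\), and
let \(m_\xi\) be the conditional measures of \(m\) given \(\xi^+=\xi\).
Let \(\mathbb P\) be the average of \(m_\xi\otimes m_\xi\) with respect
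to the law of \(\xi^+\). Both marginals of \(\mathbb P\) equal \(m\).

\begin{lemma}\label{lem:separate}
There is \(c_0>0\) such that
\begin{equation}
m\{d_q(o,\gamma_{\pm n}o)\leq c_0n\}\leq Ce^{-cn}.
\label{eq:progress}
\end{equation}
For a pair \((v,v')\), put \(x=\gamma_{-n}(v)o\) and
\(x'=\gamma_{-n}(v')o\). Then, for each fixed \(K>0\),
\begin{equation}
\mathbb P\bigl\{(x|x')^q_o\geq\min(d_q(o,x),d_q(o,x'))-K\bigr\}
\leq C_Ke^{-cn}.
\label{eq:separate}
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:crofton}, we can fix \(T\) so that the continuous function
\(f(v)=d_q(v(0),v(T))-C_0\) has positive mean. Subdivide \([0,n]\) at
the points of \(s+T\mathbb Z\), apply \eqref{eq:additive} repeatedly,
and average over \(s\in[0,T)\). This gives
\[
d_q(v(0),v(n))\geq\frac1T\int_0^{n-T}f(G_sv)\,ds-C_0,\qquad n\geq T.
\]
Now \eqref{eq:LD} gives \eqref{eq:progress} for \(\gamma_n\). The case
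of \(\gamma_{-n}\) follows by invariance of \(m\).

Use the disk model centered at \(o\). The Liouville measure is a
constant multiple of \(|\xi^+-\xi^-|^{-2}d\xi^+d\xi^-ds\). Over
\(\mathcal D\), the distance \(|\xi^+-\xi^-|\) is bounded below, and
\(s\) ranges over a set of bounded length. The density of \(\xi^+\) is
an average of Poisson kernels over \(\mathcal D\), so it is bounded
below. Hence the law of \(\xi^-\) under \(m_\xi\) has a uniformly
bounded density, and
\[
\mathbb P\{|\xi^-(v)-\xi^-(v')|\leq\varepsilon\}\leq C\varepsilon.
\]

Suppose that the event in \eqref{eq:separate} occurs and that both
widths exceed \(c_0n\). By \eqref{eq:gromov},
\((x|x')^\HH_o\geq cn-C_K\). The points \(x\) and \(x'\) lie within
bounded distance of the rays from \(o\) to \(\xi^-(v)\) and
\(\xi^-(v')\). Therefore \(|\xi^-(v)-\xi^-(v')|\leq C_Ke^{-cn}\).
Together with \eqref{eq:progress}, this proves \eqref{eq:separate}.
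\end{proof}

We also need an elementary estimate in hyperbolic three-space
\(\HH^3\), whose distance we denote by \(\dist\).

\begin{lemma}\label{lem:four}
Let \(A,A',B,W\in\HH^3\) and \(h>0\). If
\((B|W)_A\geq\dist(A,A')+h\), then
\[
\bigl|\dist(A',W)-\dist(A,W)-\dist(A',B)+\dist(A,B)\bigr|\leq2e^{-h}.
\]
\end{lemma}

\begin{proof}
The gradient of \(z\mapsto\dist(z,W)-\dist(z,B)\) has norm
\(2\sin(\vartheta/2)\), where \(\vartheta\) is the angle subtended by
\(B\) and \(W\) at \(z\). Put \(a=\dist(z,B)\), \(b=\dist(z,W)\) and
\(P=(B|W)_z\). The half-angle formula gives
\[
\sin^2\frac\vartheta2=\frac{\sinh(a-P)\sinh(b-P)}{\sinh a\,\sinh b}
\leq e^{-2P}.
\]
Since \(P\geq(B|W)_A-\dist(A,z)\), the claim follows by integrating
along the segment from \(A\) to \(A'\).
\end{proof}

We can now pass from short loops to the Lyapunov exponent. Assume again
that \(q\) is Diophantine, use the norm of Section~3, and set
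\[
F_n(t)=\int\log\|\rho_t(\gamma_n)\|\,dm.
\]

\begin{proposition}\label{prop:global}
Let \(n=\lceil(\log t)^2\rceil\). For all sufficiently large \(t\),
\[
\bigl|\chi(t^2q)-\bigl(F_{n+1}(t)-F_n(t)\bigr)\bigr|\leq Cte^{-cn}.
\]
\end{proposition}

\begin{proof}
The Hermitian norm on the solution space determines a point
\(B\in\HH^3\) with
\(\dist(B,\rho_t(\gamma)B)=2\log\|\rho_t(\gamma)\|\). Applying
\eqref{eq:rough} to a finite set of generators, we obtain
\begin{equation}
\dist\bigl(\rho_t(\gamma)B,\rho_t(\gamma')B\bigr)
\leq Ct\,d_\HH(\gamma o,\gamma'o)
\qquad\text{for all }\gamma,\gamma'\in\Gamma.
\label{eq:lipschitz}
\end{equation}
Put \(B_j(v)=\rho_t(\gamma_j(v))B\), so that \(B_0=B\) and
\(\dist(B_j,B_{j+1})\leq C_1t\). For an integer \(M\geq0\), let
\[
I_M(v)=\dist(B_{-n-1},B_M)-\dist(B_{-n},B_M).
\]
Then \(|I_M|\leq C_1t\), and invariance of \(m\) gives
\begin{equation}
\int I_M\,dm=2\bigl(F_{n+M+1}(t)-F_{n+M}(t)\bigr).
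\label{eq:increment}
\end{equation}
We compare \(I_M\) with \(I_0\). All constants below are independent of
\(M\).

Consider the event
\[
\mathcal E=\bigl\{v:(B_{-n}|B_M)_B>\dist(B,B_{-n})-(C_1+1)t\bigr\}.
\]
The sum of \((B_{-n}|B_M)_B\) and \((B|B_M)_{B_{-n}}\) is
\(\dist(B,B_{-n})\). Outside \(\mathcal E\), Lemma~\ref{lem:four}
therefore applies with \(A=B_{-n}\), \(A'=B_{-n-1}\), \(W=B_M\) and
\(h=t\). It gives
\begin{equation}
|I_M-I_0|\leq2e^{-t}\qquad\text{outside }\mathcal E.
\label{eq:good}
\end{equation}

To estimate \(m(\mathcal E)\), we first replace \(B_M\) by a point that
depends only on \(\xi^+(v)\). For \(\xi\in\partial\HH\), let
\(\gamma^*\mathcal D\) be the translate of \(\mathcal D\) containing the
point at distance \(M\) on the ray from \(o\) to \(\xi\). Put
\(W(\xi)=\rho_t(\gamma^*)B\). The distance between two asymptotic rays
is nonincreasing, so \eqref{eq:lipschitz} gives
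\(\dist(B_M(v),W(\xi^+(v)))\leq Ct\). Thus \(\mathcal E\) is contained
in
\[
\mathcal E'=\bigl\{v:\bigl(B_{-n}(v)\,|\,W(\xi^+(v))\bigr)_B
\geq\dist(B,B_{-n}(v))-C_2t\bigr\}.
\]

Suppose that \(v,v'\in\mathcal E'\) have the same forward endpoint, and
write \(A=B_{-n}(v)\) and \(A^*=B_{-n}(v')\). The point \(W\) is the
same for both. Gromov hyperbolicity of \(\HH^3\) then gives
\[
(A|A^*)_B\geq\min\bigl(\dist(B,A),\dist(B,A^*)\bigr)-C_2t-C.
\]
This inequality no longer involves \(M\). The three distances in it
come from the elements \(\gamma_{-n}(v)\), \(\gamma_{-n}(v')\) and
\(\gamma_{-n}(v)^{-1}\gamma_{-n}(v')\), each of which moves \(o\) by at
most \(2n+C\). We may therefore apply \eqref{eq:rough} to all three.
After division by \(2t\), we find that \((v,v')\) belongs to the event
in \eqref{eq:separate}, with \(K\) independent of \(t\) and \(M\). By
the Cauchy--Schwarz inequality,
\[
m(\mathcal E')^2\leq\int m_{\xi^+(v)}(\mathcal E')^2\,dm(v)
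=\mathbb P(\mathcal E'\times\mathcal E')\leq Ce^{-cn}.
\]

Combining this with \eqref{eq:increment} and \eqref{eq:good}, and
decreasing \(c\), we obtain
\[
\bigl|(F_{n+M+1}-F_{n+M})-(F_{n+1}-F_n)\bigr|\leq Cte^{-cn}
\qquad\text{for every }M\geq0.
\]
By \eqref{eq:chi}, the Ces\`aro means in \(M\) of
\(F_{n+M+1}-F_{n+M}\) converge to \(\chi(t^2q)\). The proposition
follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The sums defining \(\Lambda_k(q)\) converge absolutely by
\eqref{eq:periodbound} and Proposition~\ref{prop:freq}. The value of
\(\Lambda_0(q)\) is given by \eqref{eq:leading}.

Fix \(N\geq1\) and let \(n=\lceil(\log t)^2\rceil\). Integrate
\eqref{eq:short} for \(\gamma_n\) and for \(\gamma_{n+1}\). By
\eqref{eq:progress}, both widths are at least \(1\) outside a set of
measure \(O(e^{-cn})\). Using \eqref{eq:freqrate} and
\eqref{eq:periodbound}, we get
\[
F_{n+1}(t)-F_n(t)
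=\sum_{k=0}^N\Lambda_k(q)\,t^{1-2k}+O(t^{-2N})+O(te^{-cn}).
\]
The quantity \(te^{-cn}\) decays faster than any power of \(t^{-1}\).
Proposition~\ref{prop:global} thus gives
\[
\chi(t^2q)=\sum_{k=0}^N\Lambda_k(q)\,t^{1-2k}+O(t^{-2N}).
\]
Replacing \(N\) by \(N+1\) and absorbing the last term into the error
yields the stated remainder for every \(N\geq0\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:current}]
Let \(q\) have simple zeros. The differential \(e^{i\theta}q\) is
Diophantine for almost every \(\theta\). By Theorem~\ref{thm:main},
\eqref{eq:upper} and dominated convergence,
\[
\int_0^{2\pi}\Bigl|\frac{\chi(t^2e^{i\theta}q)}{t}
-\frac{\ell_X(\lambda_{e^{i\theta}q})}{2\pi^2(g-1)}\Bigr|\,d\theta
\longrightarrow0.
\]
Almost every element of \(Q(X)\) has simple zeros. Integrating over
\(q\) in a ball, and using \eqref{eq:upper} again, proves the first
assertion.

For the second, put \(h(\tau)=\chi(\tau^2q)\) for \(\tau\in\CC\).
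Multiplying \(q\) by \(\tau^2\neq0\) does not change the flat geodesics,
so it does not change the frequencies. It multiplies the period
\(Z_\sigma=\int_\sigma\sqrt q\), which is defined up to sign, by
\(\pm\tau\). Hence, as \(t\to+\infty\),
\[
\frac{h(t\tau)}{t}\longrightarrow
\sum_\sigma\nu_q(\sigma)\,|\re(\tau Z_\sigma)|
\]
for almost every \(\tau\), and in \(L^1_{\mathrm{loc}}(\CC)\) by
\eqref{eq:upper}. The Laplacians of these subharmonic functions
therefore converge weakly as measures.

The measure \(\frac1{2\pi}\Delta|\re(\tau Z_\sigma)|\) is
\(|\sigma|/\pi\) times length measure on the line
\(\re(\tau Z_\sigma)=0\). Its mass in the unit disk is
\(2|\sigma|/\pi\), and \(\zeta=\tau^2\) maps this line onto the ray
\(\arg\zeta=\theta_\sigma\). By the assumption on \(I\), the limit
measure gives no mass to the boundary of
\(\Sigma=\{|\tau|<1,\ \arg\tau^2\in I\}\). On the other hand, since
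\(\tau\mapsto\tau^2\) has degree two, the mass of \(\Sigma\) for
\(\frac1{2\pi}\Delta\bigl(t^{-1}h(t\tau)\bigr)\) is
\[
\frac2t\,\mu_q\{|\zeta|<t^2,\ \arg\zeta\in I\}.
\]
This quantity therefore tends to
\(\frac2\pi\sum_{\theta_\sigma\in I}\nu_q(\sigma)|\sigma|\). Setting
\(R=t^2\) gives the result.
\end{proof}

\end{document}
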